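\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathcal P}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{Counting closed Reeb orbits by a second resonance relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiplicity conjecture predicts that a Reeb flow on the standard contact sphere $S^{2n-1}$ has at least $n$ simple closed orbits. For every non-degenerate Reeb flow on this sphere, with no assumption on convexity or indices, we prove the sharp inequality $\sum_x (1+1/|\hmu(x)|)\geq n+\frac12$. Here $x$ runs over the simple closed orbits and $\hmu$ is the mean index. We prove the conjecture itself for non-degenerate flows whose orbits of negative Lefschetz sign satisfy $|\hmu|\geq 1$. No value of the Conley--Zehnder index is excluded, and the threshold is independent of the dimension. Both results come from a relation one order beyond the resonance identity of Viterbo and Rademacher. It also applies to other Liouville fillable manifolds, and it gives Anosov's conjecture for bumpy Finsler metrics under a Ricci curvature condition. The multiplicity conjecture in full generality is not settled here.
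\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from the multiplicity conjecture}
Let $\alpha$ be a contact form for the standard contact structure on $S^{2n-1}$. Equivalently, consider a smooth star-shaped hypersurface in $\C^n$. Its Reeb flow has a closed orbit by \cite{Rab}, and an irrational ellipsoid has exactly $n$ simple ones. The \emph{multiplicity conjecture}, see \cite{Ek}, says that there are always at least $n$. Its counterpart for closed geodesics is due to Anosov \cite{An}: a Finsler metric on $S^n$ should have at least as many prime closed geodesics as Katok's examples \cite{Zi}, namely $2\lfloor (n+1)/2\rfloor$.

The multiplicity conjecture holds for $n=2$ by \cite{CGH,GHHM}, and for suitably pinched hypersurfaces by \cite{EL,BLMR}. For general $n$, most of the progress has come from restricting the Conley--Zehnder index $\mu$ of the closed orbits. Long and Zhu \cite{LZ} proved the conjecture for non-degenerate convex hypersurfaces. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} proved it for all dynamically convex flows, including degenerate ones; see also \cite{CGG2}. For non-degenerate flows, dynamical convexity ($\mu\geq n+1$) was weakened to $\mu\geq n-1$ by Gutt and Kang \cite{GK}. The results closest to ours are those of Ginzburg, G\"urel and Macarini \cite{GGM} and of Duan, Liu, Long and Wang \cite{DLLW}. Besides a condition on the mean index, they exclude good closed orbits of index $0$, or of index $0,\pm1$, according to the parity of $n$. Duan, Long and Wang \cite{DLW} proved Anosov's conjecture for bumpy metrics without closed geodesics of index $0$.

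The arguments in \cite{LZ,GK,GGM,DLLW,DLW} use the common index jump theorem to select a special large degree. The index hypothesis then controls which iterates occur near that degree. In this paper we select no degree. We take a weighted sum of the Morse inequalities over all degrees, in which the oscillation of the index cancels by equidistribution. The resulting estimate involves only mean indices and signs.

\subsection{Construction of a secondary Euler characteristic}\label{sec-construction}
Let $(M^{2n-1},\xi)$ be a closed contact manifold with a Liouville filling $W$. Assume that $c_1(TW)=0$, and fix a trivialization of $\det_\C TW$, so that closed orbits in all free homotopy classes have integer indices. Denote by
\[ b_j=\dim {\rm SH}^{+,S^1}_j(W;\Q) \]
the Betti numbers of positive equivariant symplectic homology, graded by $\mu$.

\begin{dfn}\label{dfn-regular}
The sequence $(b_j)_{j\in\Z}$ is {\rm regular} if it is bounded and there are real numbers $\beta,\chi,\rho$ such that, as $s\to0^+$,
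\begin{align*}
\sum_j b_je^{-s|j|}&=\frac{\beta}{s}+o\Big(\frac1s\Big),\\
\sum_j(-1)^{j-n+1}b_je^{-s|j|}&=\frac{\chi}{s}-\frac{\rho}{2}+o(1).
\end{align*}
We call $\rho$ the {\rm secondary Euler characteristic}.
\end{dfn}

Note that $|\chi|\leq\beta$. Up to normalization, $\chi$ is the mean Euler characteristic. In practice these numbers are computed from
\begin{equation}\label{eq-progression}
\sum_{i\geq0}e^{-s|a+id|}=\frac{1}{sd}-\frac12\Big(\frac{2a}{d}-1\Big)+o(1)\qquad(a\in\Z,\ d>0).
\end{equation}
Thus, if $d$ is even, a family of classes in degrees $a,a+d,a+2d,\dots$ contributes $1/d$ to $\beta$. It contributes $\pm1/d$ to $\chi$ and $\pm(2a/d-1)$ to $\rho$, where the sign is $(-1)^{a-n+1}$. For the ball there is exactly one such family, with $a=n+1$ and $d=2$ (see \cite{BO}). Hence
\begin{equation}\label{eq-ball}
\beta=\chi=\frac12,\qquad \rho=n.
\end{equation}

Now let $\alpha$ be a contact form for $\xi$ which is non-degenerate, meaning that all closed orbits, including iterates, are non-degenerate. Write $\PP$ for the set of simple closed orbits. For $x\in\PP$ with linearized return map $P_x$, set
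\[ \hmu(x)=\lim_{k\to\infty}\frac{\mu(x^k)}{k},\qquad
\sigma_x=(-1)^{\mu(x)-n+1}=\operatorname{sign}\det(I-P_x). \]
We call $\sigma_x$ the Lefschetz sign of $x$. The iterate $x^k$ is \emph{good} if $\mu(x^k)\equiv\mu(x)$ mod $2$. Either all iterates of $x$ are good, or only the odd ones are. When $\hmu(x)\neq0$, define
\begin{equation}\label{eq-weights}
(\epsilon_x,\ell_x)=
\begin{cases}
\big(1,\ 1/|\hmu(x)|\big)&\text{if $x^2$ is good},\\
\big(0,\ 1/(2|\hmu(x)|)\big)&\text{otherwise}.
\end{cases}
\end{equation}
The number $\ell_x$ is the average number of good iterates of $x$ per degree.

\section{Main results and applications}\label{sec-results}

Throughout this section, $W$ is as in Section \ref{sec-construction} and all contact forms are non-degenerate. The other results rest on the following one.

\begin{theorem}[Second resonance relation]\label{thm-main}
Suppose that $(b_j)$ is regular, that $\PP$ is finite, and that $\hmu(x)\neq0$ for all $x\in\PP$. Then
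\begin{equation}\label{eq-first}
\sum_{x\in\PP}\sigma_x\ell_x=\chi
\end{equation}
and
\begin{equation}\label{eq-second}
\Big|\rho-\sum_{x\in\PP}\sigma_x\epsilon_x\Big|\leq\sum_{x\in\PP}\ell_x-\beta.
\end{equation}
\end{theorem}

The identity \eqref{eq-first} is not new. It is the resonance identity of Viterbo \cite{Vi} and Rademacher \cite{Ra}; see \cite{GKe} for its contact version. The new statement is \eqref{eq-second}, whose left-hand side counts orbits with weights $0,\pm1$.

\begin{theorem}[Multiplicity]\label{thm-mult}
Suppose that $(b_j)$ is regular.
\begin{enumerate}
\item If $|\hmu(x)|\geq1$ for every $x\in\PP$ with $\sigma_x=-1$, then
\[ \#\PP\geq\rho+\beta-\chi\geq\rho. \]
\item If $0<\delta\leq1$ and $|\hmu(x)|\geq\delta$ for every $x\in\PP$, then $\#\PP\geq\delta|\rho|$.
\end{enumerate}
\end{theorem}

\begin{cor}[Spheres]\label{cor-sphere}
Let $\alpha$ be a non-degenerate contact form on the standard contact sphere $S^{2n-1}$.
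\begin{enumerate}
\item With the convention $1/0=\infty$, one always has
\begin{equation}\label{eq-sphere}
\sum_{x\in\PP}\Big(1+\frac{1}{|\hmu(x)|}\Big)\geq n+\frac12.
\end{equation}
\item If every simple closed orbit with $\det(I-P_x)<0$ has $|\hmu(x)|\geq1$, then there are at least $n$ simple closed orbits.
\item If all simple closed orbits have $|\hmu(x)|\geq\delta$, where $0<\delta\leq1$, then there are at least $\delta n$ of them.
\end{enumerate}
\end{cor}

\begin{proof}
In (1) we may assume that the sum is finite, so Theorem \ref{thm-main} applies. By \eqref{eq-ball} and \eqref{eq-second}, we have $n+\frac12\leq\sum_x(\sigma_x\epsilon_x+\ell_x)$, which implies \eqref{eq-sphere}. Parts (2) and (3) follow from Theorem \ref{thm-mult} and \eqref{eq-ball}.
\end{proof}

Every irrational ellipsoid gives equality in \eqref{eq-sphere}; see Section \ref{sec-ex}.

\medskip

An advantage of the mean index is that it can be bounded below by a trace. This leads to a curvature condition. Write a star-shaped hypersurface as $\Sigma=\{H=1\}$, where $H$ is smooth and positive on $\C^n\setminus\{0\}$ and positively homogeneous of degree $2$. Put
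\[ \kappa=\min_{z\in\Sigma}\,\min_{L}\,\tr\big(H''(z)|_L\big),\qquad
\Lambda=\max_{z\in\Sigma}\|H''(z)\|, \]
where $L$ runs over the Lagrangian subspaces of $\C^n$ and $\|\cdot\|$ is the operator norm.

\begin{theorem}[Curvature criterion]\label{thm-curv}
If $\Sigma$ is non-degenerate and $\kappa>0$, then $\Sigma$ carries at least $n\min\{1,2\kappa/\Lambda\}$ closed characteristics. In particular, it carries at least $n$ if $\kappa\geq\Lambda/2$.
\end{theorem}

The round sphere has $\kappa=n\Lambda$, so it satisfies the last condition with a margin of a factor $2n$. The condition holds whenever the sum of the $n$ smallest eigenvalues of $H''$ is everywhere at least $\Lambda/2$. In particular, it allows negative principal curvatures.

\begin{cor}[Vanishing symplectic homology]\label{cor-vanishing}
Suppose that ${\rm SH}_*(W;\Q)=0$, and put $h^i=\dim H^i(W;\Q)$. If $|\hmu(x)|\geq1$ whenever $\sigma_x=-1$, then
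\[ \#\PP\geq\sum_{i\ {\rm even}}(n-i)h^i-\sum_{i\ {\rm odd}}(n-i-1)h^i. \]
\end{cor}

\begin{proof}
In this case ${\rm SH}^{+,S^1}_*(W)\cong (H_*(W,M)\otimes H_*(BS^1))_{*+n-1}$ by \cite{BO}. So each basis element of $H^i(W)\cong H_{2n-i}(W,M)$ gives a family as in \eqref{eq-progression}, with $a=n-i+1$ and $d=2$. Therefore $\rho=\sum_i(-1)^i(n-i)h^i$ and $\beta-\chi=\sum_{i\ {\rm odd}}h^i$. Now apply Theorem \ref{thm-mult}(1).
\end{proof}

Next we consider closed geodesics. Let $Q$ be a closed simply connected manifold with $H^*(Q;\Q)=\Q[u]/(u^{m+1})$, where $\deg u=d$. Set
\[ \rho(Q)=\begin{cases} d+1&\text{if $d$ is odd (and so $m=1$)},\\ dm(m+1)/2&\text{if $d$ is even}.\end{cases} \]
For the rank one symmetric spaces this is the number of prime closed geodesics in Katok's examples \cite{Zi}. For a geodesic, $\mu$ denotes the Morse index, and $\Ric$ denotes the trace of the flag curvature operator in the direction of the unit tangent vector.

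\begin{theorem}[Closed geodesics]\label{thm-finsler}
A bumpy Finsler metric on $Q$ has at least $\rho(Q)$ oriented prime closed geodesics in each of the following cases.
\begin{enumerate}
\item Every prime closed geodesic $c$ with $\mu(c)\equiv\dim Q$ {\rm mod} $2$ has $\hmu(c)\geq1$.
\item The flag curvature is at most $1$, and $\int_c\Ric\geq\pi$ for every prime closed geodesic $c$.
\end{enumerate}
For $Q=S^n$, Anosov's conjecture therefore holds in both cases.
\end{theorem}

In (2) the flag curvature need not be non-negative. For comparison, on the unit sphere $S^n$ the integral equals $2\pi(n-1)$.

\medskip

Finally, a contact form is called \emph{lacunary} if the indices of all its closed orbits, including iterates, have the same parity. On prequantization bundles, Abreu and Macarini \cite{AM1} computed the number of simple closed orbits of such a form. In \cite{AM2} they study multiplicity on manifolds with periodic equivariant symplectic homology. The next result needs no periodicity.

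\begin{theorem}[Invariance]\label{thm-lacunary}
Suppose that $(M,\xi)$ has a lacunary contact form with exactly $r<\infty$ simple closed orbits, all of non-zero mean index. Then $(b_j)$ is regular, $r=|\rho|$, and every lacunary contact form for $\xi$ has exactly $r$ simple closed orbits.
\end{theorem}

The theorems above are proved in Section \ref{sec-proofs}. Two limitations should be stated.

\medskip

(a) Non-degeneracy is essential to the argument. It guarantees that $\mu(x^k)-k\hmu(x)$ has mean zero. For a degenerate orbit, the degrees of the local homology can be shifted by a constant, and this shift would appear in \eqref{eq-second}.

\medskip

(b) We do not exclude a non-degenerate counterexample to the multiplicity conjecture. By Corollary \ref{cor-sphere}(3), a counterexample with $r<n$ simple orbits must have one with $|\hmu|\leq r/n$. The second example below shows that the index iteration formula and the rational Morse inequalities cannot rule this out.

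\section{Two computational examples}\label{sec-ex}

Consider the ellipsoid $\sum_i\pi|z_i|^2/a_i=1$, with all ratios $a_i/a_l$ irrational for $i\neq l$. Its simple orbits $x_1,\dots,x_n$ satisfy
\[ \mu(x_i^k)=2k+\sum_{l\neq i}\big(2\lfloor ka_i/a_l\rfloor+1\big),\qquad
\hmu(x_i)=2a_i\sum_l\frac1{a_l}. \]
Hence $\sigma_{x_i}=\epsilon_{x_i}=1$ and $\sum_i1/\hmu(x_i)=\frac12$. Both sides of \eqref{eq-second} vanish, and \eqref{eq-sphere} is an equality.

\medskip

The second example consists of index data only; we do not claim that a Reeb flow realizes it. Let $n\geq6$ be even and put $m=n-2$. Choose positive irrational numbers with $u_1+u_2=m+1$ and $v_1+v_2=m$. For $i=1,2$ define
\[ \mu(y_i^k)=2\Big\lfloor\frac{k}{u_i}\Big\rfloor+1,\qquad
\mu(z_i^k)=2\Big\lfloor\frac k2+\frac{k}{2v_i}\Big\rfloor+1-k. \]
These are the index sequences of paths in ${\rm Sp}(2n-2)$ with one irrational rotation block and all other blocks hyperbolic. All iterates of $y_i$ are good, and $\lfloor ju_i\rfloor$ of them have index at most $2j-1$. Only the odd iterates of $z_i$ are good, and $\lfloor((2j+1)v_i+1)/2\rfloor$ of them have index at most $2j$. Thus the numbers $c_j$ of good iterates of index $j$ vanish for $j<0$, and
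\[ c_0=\frac m2,\qquad c_1=m,\qquad c_{2j}=m,\qquad c_{2j+1}=m+1\qquad(j\geq1). \]
Put $d_j=0$ for $j\leq0$, put $d_1=m/2$, and for $j\geq1$ put
\[ d_{2j}=\min\Big\{\frac m2+j-1,\ m\Big\},\qquad d_{2j+1}=m-d_{2j}. \]
Then $c_j=b_j+d_j+d_{j+1}$, where $b_j$ are the Betti numbers of the ball. So these four formal orbits generate a complex with the required homology. They give equality in \eqref{eq-second}: the left-hand side is $n-2$, and the right-hand side is $\frac{m+1}{2}+\frac m2-\frac12=n-2$.

\section{Index sequences and Morse systems}\label{sec-algebra}

\subsection{The Abel sum of an index sequence}

\begin{dfn}
An {\rm index sequence} is a function on the positive integers of the form
\begin{equation}\label{eq-index}
\mu(k)=ak+\sum_{i=1}^p\big(2\lfloor k\theta_i\rfloor+1\big),\qquad a\in\Z,\quad p\geq0,\quad\theta_i\in\R\setminus\Q.
\end{equation}
Its mean index is $\hmu=a+2\sum_i\theta_i$. We call $k$ {\rm good} if $\mu(k)\equiv\mu(1)$ {\rm mod} $2$.
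\end{dfn}

If $a$ is even, every $k$ is good. If $a$ is odd, exactly the odd $k$ are good. We define $\epsilon$ and $\ell$ by \eqref{eq-weights}. For irrational $\theta$ we have
\begin{equation}\label{eq-negative}
-(2\lfloor k\theta\rfloor+1)=2\lfloor-k\theta\rfloor+1,
\end{equation}
so the negative of an index sequence is an index sequence.

\begin{lemma}\label{lem-abel}
If $\mu$ is an index sequence with $\hmu\neq0$, then, as $s\to0^+$,
\[ \sum_{k\ {\rm good}}e^{-s|\mu(k)|}=\frac{\ell}{s}-\frac{\epsilon}{2}+o(1). \]
\end{lemma}

\begin{proof}
After replacing $\mu$ by $-\mu$ if necessary, assume that $\hmu>0$. Write
\[ \mu(k)=k\hmu+g(k),\qquad g(k)=\sum_{i=1}^p\big(1-2\{k\theta_i\}\big), \]
where $\{\cdot\}$ is the fractional part. Since $|g|\leq p$, only finitely many $\mu(k)$ are negative. Removing the absolute value therefore changes the sum by $o(1)$.

Put $z=e^{-s\hmu}$. Uniformly in $k$, we have $e^{-s\mu(k)}=z^k(1-sg(k)+O(s^2))$. Since $\sum_k z^k=O(1/s)$, this gives
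\begin{equation}\label{eq-expand}
\sum_{k\ {\rm good}}e^{-s\mu(k)}=\sum_{k\ {\rm good}}z^k-s\sum_{k\ {\rm good}}g(k)z^k+O(s).
\end{equation}
The first sum on the right equals
\[ \frac{1}{e^{s\hmu}-1}=\frac{1}{s\hmu}-\frac12+O(s)
\qquad\text{or}\qquad
\frac{1}{2\sinh(s\hmu)}=\frac{1}{2s\hmu}+O(s), \]
according to whether all $k$ or only the odd $k$ are good. In both cases this is $\ell/s-\epsilon/2+O(s)$.

It remains to show that the middle term in \eqref{eq-expand} tends to zero. By Weyl's theorem, both $(k\theta_i)_k$ and $((2k-1)\theta_i)_k$ are equidistributed modulo $1$. As $\int_0^1(1-2t)\,dt=0$, the partial sums
\[ G(N)=\sum_{k\leq N,\ k\ {\rm good}}g(k) \]
are $o(N)$. So for each $\eta>0$ there is $C_\eta$ with $|G(N)|\leq\eta N+C_\eta$ for all $N$. Summation by parts yields
\[ s\,\Big|\sum_{k\ {\rm good}}g(k)z^k\Big|
=s(1-z)\Big|\sum_{N\geq1}G(N)z^N\Big|
\leq\frac{\eta s}{1-z}+C_\eta s. \]
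The right-hand side tends to $\eta/\hmu$, and $\eta$ is arbitrary.
\end{proof}

No rational independence of the $\theta_i$ is needed here, because each angle is averaged separately.

\subsection{Weighted Morse inequalities}

\begin{lemma}\label{lem-morse}
Let $C_*$ be a $\Z$-graded chain complex over a field, and suppose that the numbers $c_j=\dim C_j$ are bounded. Put $b_j=\dim H_j(C)$. Then, for every $s>0$,
\[ \Big|\sum_j(-1)^j(c_j-b_j)e^{-s|j|}\Big|\leq\tanh\Big(\frac s2\Big)\sum_j(c_j-b_j)e^{-s|j|}. \]
\end{lemma}

\begin{proof}
Let $d_j\geq0$ be the rank of $\partial:C_j\to C_{j-1}$, so that $c_j-b_j=d_j+d_{j+1}$. Put $w_j=e^{-s|j|}$. All series converge absolutely, and
\begin{align*}
\sum_j(-1)^j(c_j-b_j)w_j&=\sum_j(-1)^jd_j(w_j-w_{j-1}),\\
\sum_j(c_j-b_j)w_j&=\sum_jd_j(w_j+w_{j-1}).
\end{align*}
Since $w_j/w_{j-1}=e^{\pm s}$, we have $|w_j-w_{j-1}|=\tanh(s/2)(w_j+w_{j-1})$. The triangle inequality finishes the proof.
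\end{proof}

The following notion lets us treat Reeb orbits and closed geodesics together.

\begin{dfn}
Fix an integer $n$. A {\rm Morse system} consists of index sequences $(\mu_x)_{x\in\PP}$ and a chain complex over $\Q$ with one basis element, of degree $\mu_x(k)$, for each $x\in\PP$ and each good $k$. We write $b_j$ for its Betti numbers and put $\sigma_x=(-1)^{\mu_x(1)-n+1}$.
\end{dfn}

\begin{prop}\label{prop-system}
Theorems \ref{thm-main} and \ref{thm-mult} hold for every Morse system.
\end{prop}

\begin{proof}
Assume the hypotheses of Theorem \ref{thm-main}. Each $\mu_x(k)$ stays within bounded distance of $k\hmu(x)$, so the dimensions $c_j$ of the chain groups are bounded. All good iterates of $x$ have the same parity. Hence Lemma \ref{lem-abel} and Definition \ref{dfn-regular} give
\[ \sum_j(-1)^{j-n+1}(c_j-b_j)e^{-s|j|}
=\frac1s\Big(\sum_x\sigma_x\ell_x-\chi\Big)+\frac12\Big(\rho-\sum_x\sigma_x\epsilon_x\Big)+o(1) \]
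and
\[ \tanh\Big(\frac s2\Big)\sum_j(c_j-b_j)e^{-s|j|}=\frac12\Big(\sum_x\ell_x-\beta\Big)+o(1). \]
By Lemma \ref{lem-morse}, the first expression stays bounded as $s\to0^+$. This is \eqref{eq-first}. Passing to the limit in Lemma \ref{lem-morse} then gives \eqref{eq-second}.

For Theorem \ref{thm-mult} we may assume that $\PP$ is finite.

In part (1), we first check that no mean index vanishes. Suppose that $\hmu(x)=0$. Then $\sigma_x=1$ by hypothesis, and infinitely many good iterates of $x$ have the same degree $j\equiv n-1$ mod $2$. All generators in degrees $j\pm1$ come from elements of sign $-1$. These have non-zero mean index, so $c_{j-1}$ and $c_{j+1}$ are finite. Thus $b_j=\infty$, which contradicts regularity.

So \eqref{eq-first} and \eqref{eq-second} hold. The former says that $\sum_x\ell_x=\chi+2\sum_{\sigma_x=-1}\ell_x$. Substituting this into the latter, we get
\[ \rho+\beta-\chi\leq\sum_{\sigma_x=1}\epsilon_x+\sum_{\sigma_x=-1}(2\ell_x-\epsilon_x). \]
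Each term of the last sum equals $2/|\hmu(x)|-1$ or $1/|\hmu(x)|$, and so is at most $1$. The right-hand side is therefore at most $\#\PP$.

For part (2), use \eqref{eq-first} to rewrite \eqref{eq-second} as
\[ \Big|\rho-\delta\chi-\sum_x\sigma_x(\epsilon_x-\delta\ell_x)\Big|\leq\sum_x\ell_x-\beta. \]
Since $\delta|\chi|\leq\beta$, it follows that
\[ |\rho|\leq\sum_x\big(|\epsilon_x-\delta\ell_x|+\ell_x\big). \]
If $\epsilon_x=1$, then $\ell_x\leq1/\delta$, and the summand is $1+(1-\delta)\ell_x\leq1/\delta$. If $\epsilon_x=0$, then $\ell_x\leq1/(2\delta)$, and the summand is $(1+\delta)\ell_x\leq1/\delta$. Hence $|\rho|\leq\#\PP/\delta$.
\end{proof}

\section{Mean index and curvature}\label{sec-curvature}

We use the standard description of the mean index as a rotation number; see \cite{Ru,SZ}. Let $S(t)$ be a path of real symmetric operators on $\C^N$, and let $\Phi$ solve $\dot\Phi=iS(t)\Phi$ with $\Phi(0)=I$. Choose a real basis of a Lagrangian subspace $L_0$. Let $Z(t)\in{\rm GL}(N,\C)$ be the matrix whose columns are the images of this basis under $\Phi(t)$. These columns span $L_t=\Phi(t)L_0$.

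Consider the Conley--Zehnder index of $\Phi|_{[0,T]}$, and the Maslov index of $(L_t)_{t\in[0,T]}$ relative to a fixed Lagrangian subspace. Each differs from $\frac1\pi\big[\arg\det Z(t)\big]_0^T$ by a quantity bounded in terms of $N$ alone. Moreover,
\begin{equation}\label{eq-rotation}
\frac{d}{dt}\arg\det Z(t)=\operatorname{Im}\tr(Z^{-1}\dot Z)=\tr\big(S(t)|_{L_t}\big).
\end{equation}
Indeed, the middle term is unchanged by a constant real change of basis. So at any given time we may assume that the columns $e_j$ of $Z$ are orthonormal. Then $Z$ is unitary, and the middle term is $\sum_j\langle Se_j,e_j\rangle_\R$.

\begin{lemma}\label{lem-hyp}
If $\kappa>0$, every closed orbit $x$ on $\Sigma=\{H=1\}$ satisfies $\hmu(x)\geq2\kappa/\Lambda$.
\end{lemma}

\begin{proof}
The Reeb field of the standard Liouville form on $\Sigma$ is $R=i\nabla H$. By homogeneity, the linearized flow on $\C^n$ preserves the splitting $\xi\oplus\operatorname{span}_\R(z,R)$. It also preserves the frame $(z,R)$ of the second summand, which is defined on all of $\Sigma$. Hence $\hmu(x)$ can be computed in $\C^n$, with $S(t)=H''(x(t))$. If $x$ has period $T$, then \eqref{eq-rotation} gives $\hmu(x)\geq\kappa T/\pi$.

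Next, $v=\dot x$ has mean zero and satisfies $|\dot v|\leq\Lambda|v|$. By Wirtinger's inequality,
\[ \Big(\frac{2\pi}{T}\Big)^2\int_0^T|v|^2\,dt\leq\int_0^T|\dot v|^2\,dt\leq\Lambda^2\int_0^T|v|^2\,dt. \]
Thus $T\geq2\pi/\Lambda$, which is Yorke's bound \cite{Yo}. The lemma follows.
\end{proof}

\begin{lemma}\label{lem-ricci}
On a Finsler manifold with flag curvature at most $1$, every closed geodesic $c$ satisfies $\hmu(c)\geq\frac1\pi\int_c\Ric$.
\end{lemma}

\begin{proof}
Let $N+1$ be the dimension of the manifold, and parametrize $c$ by arc length on $\R$. In a parallel orthonormal frame, normal Jacobi fields solve $\ddot y+K(t)y=0$, where $K$ is symmetric, $K\leq I$ and $\tr K=\Ric$. For $w=\dot y+iy\in\C^N$ this reads $\dot w=iSw$ with $S=\operatorname{diag}(I,K)$. The $N$ smallest eigenvalues of $S$ are those of $K$. Therefore $\tr(S|_L)\geq\Ric$ for every real $N$-dimensional subspace $L$.

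Take $L_0=\{y=0\}$. The Maslov index of $L_t$ relative to $L_0$ counts conjugate points, up to bounded endpoint terms. By the Morse index theorem, the number of conjugate points along $c^k$ is its index with fixed endpoints. This differs from $\mu(c^k)$ by a bounded amount. Now integrate \eqref{eq-rotation} over $k$ periods, divide by $k\pi$, and let $k\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

We need two published facts about a non-degenerate contact form on $M=\partial W$.
\begin{enumerate}
\item[(i)] For each simple closed orbit $x$, the function $k\mapsto\mu(x^k)$ has the form \eqref{eq-index} with $p\leq n-1$. This is the iteration formula \cite[Theorem 8.3.1]{Lo} when no eigenvalue of $P_x$ is a root of unity.
\item[(ii)] The $\Q$-vector space with basis the good closed orbits, graded by $\mu$, carries a differential whose homology is ${\rm SH}^{+,S^1}_*(W;\Q)$. See \cite[Proposition 3.3]{GG}, and also \cite{BO}.
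\end{enumerate}

\begin{proof}[Proofs of Theorems \ref{thm-main} and \ref{thm-mult}]
By (i) and (ii), the closed orbits form a Morse system whose Betti numbers are those of Section \ref{sec-construction}. Apply Proposition \ref{prop-system}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-curv}]
By Lemma \ref{lem-hyp}, Corollary \ref{cor-sphere}(3) applies with $\delta=\min\{1,2\kappa/\Lambda\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-finsler}]
By Lemma \ref{lem-ricci}, condition (2) implies condition (1). So assume (1), and put $n=\dim Q$. We first show that the closed geodesics form a Morse system.

Bott's formula \cite{Bo,Ra} states that $\mu(c^k)=\sum_{\zeta^k=1}I_c(\zeta)$. Here $I_c:S^1\to\Z$ is invariant under conjugation and locally constant away from the spectrum of the linearized return map. Since the metric is bumpy, this spectrum contains no root of unity. Away from it, $I_c$ is therefore an integer constant plus an integer combination of characteristic functions of arcs $\{e^{2\pi it}:|t|<\theta\}$, with $\theta\in(0,\frac12)$ irrational. Such an arc contains $2\lfloor k\theta\rfloor+1$ of the $k$-th roots of unity. Together with \eqref{eq-negative}, this shows that $k\mapsto\mu(c^k)$ is an index sequence.

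Let $\mathcal LQ$ be the free loop space. Filter the rational $S^1$-equivariant chain complex of $(\mathcal LQ,Q)$ by energy. The critical values are discrete. Across each of them, the relative homology has one generator in degree $\mu(c^k)$ for each good $c^k$ at that level; see \cite{Ra}. Cancelling acyclic summands level by level produces a complex generated by the good closed geodesics, with homology $H_*^{S^1}(\mathcal LQ,Q;\Q)$.

The Poincar\'e series of this homology is computed in \cite[Section 2]{Ra}. For odd $d$ it is
\[ t^{d-1}\Big(\frac{1}{1-t^2}+\frac{t^{d-1}}{1-t^{d-1}}\Big). \]
For even $d$, with $D=d(m+1)-2$, it is
\[ t^{d-1}\Big(\frac{1}{1-t^2}+\frac{t^{D}}{1-t^{D}}\Big)\frac{1-t^{dm}}{1-t^d}. \]
In both cases all degrees that occur have the parity of $n-1$, and the sequence of Betti numbers is regular by \eqref{eq-progression}.

For odd $d$, formula \eqref{eq-progression} gives $\rho=(d-2)+3=d+1$. For even $d$, put $a_i=d-1+id$ for $0\leq i<m$, so that $\sum_ia_i=mD/2$. Then
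\[ \rho=\sum_{i=0}^{m-1}\Big((a_i-1)+\Big(\frac{2a_i}{D}+1\Big)\Big)=\frac{m(D+2)}{2}=\frac{dm(m+1)}{2}. \]
Thus $\rho=\rho(Q)$. Finally, $\sigma_c=-1$ exactly when $\mu(c)\equiv n$ mod $2$. So the result follows from Theorem \ref{thm-mult}(1) for Morse systems, that is, from Proposition \ref{prop-system}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lacunary}]
For a lacunary form, all closed orbits are good, all signs $\sigma_x$ agree, and the differential in (ii) vanishes. Hence $b_j$ is the number of closed orbits of index $j$. Applying Lemma \ref{lem-abel} to the given form shows that $(b_j)$ is regular and that $|\rho|=r$. Put $B=\sup_jb_j<\infty$.

Let $\alpha'$ be another lacunary form. None of its orbits has zero mean index, since otherwise some $b_j$ would be infinite. Suppose that $x_1,\dots,x_N$ are distinct simple orbits of $\alpha'$ with positive mean index. By Dirichlet's approximation theorem, there are $T>0$ and positive integers $k_i$ with $|k_i\hmu(x_i)-T|\leq1$ for all $i$. By (i), the indices $\mu(x_i^{k_i})$ all lie in $[T-n,T+n]$. Therefore $N\leq(2n+1)B$.

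The same argument bounds the number of simple orbits with negative mean index. So $\alpha'$ has finitely many simple closed orbits. Lemma \ref{lem-abel}, now applied to $\alpha'$, shows that their number is $|\rho|=r$.
\end{proof}

\end{document}
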